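\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=27mm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{fact}{Fact}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{question}{Question}

\newcommand{\QII}{\mathcal Q^{\parallel}}
\newcommand{\QIIp}{\mathcal Q^{\parallel,pub}}
\newcommand{\RIIp}{\mathcal R^{\parallel,pub}}
\newcommand{\Sing}{\mathit{Sing}}
\newcommand{\F}{\mathbb F}
\newcommand{\LL}{\mathcal L}
\newcommand{\OO}{\mathcal O}
\newcommand{\E}{\mathop{\mathbf E}\nolimits}
\newcommand{\one}{\mathbf 1}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\Hel}{\operatorname{Hel}}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Quantum versus classical simultaneity\\ for total functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

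\begin{document}
\maketitle

\begin{abstract}
We construct a \emph{total} Boolean function $\Sing$ on $N+N$ bits that exponentially separates quantum from classical simultaneous message passing (SMP). It can be computed with $O(\log N)$ qubits and no shared resources, while its classical SMP complexity is $\Theta(\sqrt N)$ even with shared randomness.

Gavinsky obtained such a separation for a partial function, with the bounds $O((\log N)^2)$ and $\Omega(\sqrt{N/\log N})$, and asked whether a total function could witness it. The largest gap known for total functions was quadratic.
\end{abstract}

\section{Introduction}

Most known exponential advantages of quantum communication rely on a \emph{promise}: the protocol may fail on inputs that are close to the border between the two answers. A \emph{total} function grants no such licence. This work removes the promise from the separation between quantum and classical simultaneous messages.

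\paragraph{Simultaneous messages.}
In the SMP model Alice and Bob each send a single message to a referee, who must output the value of the function. We write $\QII$ for the quantum model with no shared resources. We write $\QIIp$ and $\RIIp$ for the quantum and the classical model with shared randomness.

In 2001 Buhrman, Cleve, Watrous and de Wolf~\cite{BCWW01} showed that equality is easy for $\QII$. It is hard for classical SMP with private coins~\cite{NS96}, but trivial for $\RIIp$. In 2004 Bar-Yossef, Jayram and Kerenidis~\cite{BJK04} separated quantum SMP from $\RIIp$ by a \emph{relation}. In 2017 Gavinsky~\cite{G17} did so by a \emph{partial function}, whose complexity is $O((\log N)^2)$ in $\QII$ and $\Omega(\sqrt{N/\log N})$ in $\RIIp$. He asked whether $\QII$, or at least $\QIIp$, can be super-polynomially stronger than $\RIIp$ on a \emph{total function}.

\paragraph{Removing the promise.}
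In 2026 Gavinsky~\cite{G26a} found a total function that exponentially separates quantum from classical \emph{interactive} communication, and Le Gall~\cite{LG26} improved the parameters. Their protocols need at least two consecutive messages: an address is computed first, and a certificate found at that address is checked afterwards. For simultaneous messages, the best previous separation by a total function that we know of is quadratic: $O(\sqrt N)$ qubits against $\Omega(N)$ bits~\cite{G26b}. (That lower bound also holds for one-way protocols.)

We answer the question of~\cite{G17} by a total function $\Sing$ with
\[
\QII(\Sing)\in\Theta(\log N)\qquad\text{and}\qquad \RIIp(\Sing)\in\Theta(\sqrt N).
\]
Both bounds also improve on those of~\cite{G17}. Unlike that work, we make no claim about the time needed to evaluate the function.

\paragraph{The technical difficulty.}
The lower bound of~\cite{G17} uses independent noise in the coordinates of the input. Such noise can be turned up gradually, which creates the borderline inputs that a promise has to exclude. We replace it by \emph{algebraic} noise, whose presence is an exact identity. The coordinates then cease to be independent, and our main technical step (Lemma~\ref{l:transfer}) shows that short messages cannot exploit this.

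Several ingredients are borrowed. Hiding the correlation between the inputs behind a permutation and a small-bias shift comes from~\cite{G17}. So does bounding it, through the chain rule, by products of per-coordinate informations; Lemma~\ref{l:product} extends that argument. Testing a multiplicative identity on additively shared codewords underlies the fully linear PCPs of~\cite{BBCGI19}, which are used in~\cite{G26a,LG26}. Combining bounded independence with noise is a theme of~\cite{HLV18}, and our exponentially weighted norms are in the spirit of Combes and Thomas~\cite{CT73}.

\section{Preliminaries}

Entropy and mutual information are measured in nats. The letter $C$ stands for positive absolute constants, not necessarily equal. Expectations and norms refer to the uniform distribution unless another one is indicated. For a non-negative function $p$ on a finite set, let
\[
\Ent(p)=\E[p\ln p]-\E[p]\ln\E[p],\qquad
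\Hel(p)=\E\big(\sqrt p-\sqrt{\E[p]}\big)^2 .
\]

\begin{fact}[Han's inequality, see~\cite{BLM13}]\label{f:han}
Let $p\ge0$ be a function on a product of $m$ finite sets, and let $p_k$ be its average over the $k$-th coordinate. Then $\sum_k\Ent(p_k)\le(m-1)\Ent(p)$.
\end{fact}

\subsection{Communication complexity}

A protocol must be correct with probability at least $2/3$ on every input, and its cost is the largest total length of the two messages. In $\RIIp$ all three participants see the random string. We use the \emph{swap test}~\cite{BCWW01}, which accepts a pair of pure states $\phi,\psi$ with probability $(1+|\ip\phi\psi|^2)/2$.

\subsection{Function fields}

We follow the terminology of~\cite{Sti09}. For a divisor $H$ of a function field $K/\F_q$ and a place $P$, let $\OO_P(H)=\{f\in K: v_P(f)\ge-v_P(H)\}$ and $\LL(H)=\bigcap_P\OO_P(H)$. The Riemann--Roch theorem gives $\dim\LL(H)=\deg H+1-\mathrm{genus}(K)$ whenever $\deg H\ge2\,\mathrm{genus}(K)-1$.

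\begin{fact}[Golod--Shafarevich criterion~\cite{Ser83,Sch92,NX01}]\label{f:gs}
Let $S$ be a finite non-empty set of places of $K_0/\F_q$. Suppose that $K_0$ has an unramified Galois extension with group $(\mathbb Z/2)^r$ in which $S$ splits completely, and that $r\ge2+2\sqrt{|S|+1}$. Then the maximal unramified pro-$2$ extension of $K_0$ in which $S$ splits completely is infinite.
\end{fact}

We apply it in the standard way. Fix a prime $\ell>11000$, put $q=\ell^2$ and let
\[
K_0=\F_q\Big(\xi,\ \sqrt{\textstyle\prod_{k=1}^{402}(\xi-k)}\Big),
\]
a field of genus $200$. Adjoining $\sqrt{(\xi-1)(\xi-k)}$ for $2\le k\le402$ gives an extension of $K_0$ with group $(\mathbb Z/2)^{400}$. It is unramified: over $\F_q(\xi)$ only the places $\xi=1,\dots,402$ ramify, with index $2$, and they do so already in $K_0$. Every element of $\F_\ell$ is a square in $\F_q$, so the places $\xi=b$ with $b\in\F_\ell\setminus\{1,\dots,402\}$ split completely. Hence Fact~\ref{f:gs} applies to a set $S$ of $20000$ rational places of $K_0$.

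An infinite pro-$2$ group has a quotient of every order $2^k$. So for every large power of two $n$ there is an unramified Galois extension $K/K_0$ of degree $n$ in which $S$ splits completely. Its constant field is $\F_q$ and its genus is $199n+1$. Let $G$ be its Galois group. The stabiliser of a place $P$ has order equal to the relative degree of $P$, so for all places $P,P'$
\begin{equation}\label{e:orbit}
\Pr_{g\in G}[g^{-1}P=P']\le\frac{\deg P}{n}.
\end{equation}

Let $Z$ be the sum of the $n$ places above one element of $S$, and let $\mathcal E$ be the set of the $19999n$ rational places above the other elements. Both are $G$-invariant. Put
\[
D_1=400Z,\qquad D_2=800Z,\qquad D=D_1+D_2 .
\]
Riemann--Roch applies to all divisors of degree at least $399n$. In particular, if $H\in\{D_1,D_2,D\}$ and $E$ is effective with $\deg E\le n$, then
\begin{equation}\label{e:onto}
\LL(H)\longrightarrow\prod\nolimits_P\OO_P(H)/\OO_P(H-E)\quad\text{is surjective.}
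\end{equation}

\subsection{Twisted singularity}

Let $V=\LL(D)^{6\times6}$. This space of matrices has dimension $\Theta(n)$, and $G$ acts on it entrywise. Fix a multiset $T\subseteq V$, whose size is a power of two in $\Theta(n^7)$, such that
\begin{equation}\label{e:bias}
\big|\E_{\tau\in T}\varphi(\tau)\big|\le n^{-3}\quad\text{for every character $\varphi\ne1$ of $V$.}
\end{equation}
This is a small-bias space~\cite{NN93}; a random multiset works, by Hoeffding's inequality and the union bound. The size of $\Gamma=G\times T$ is a power of two, so we may identify $\Gamma$, arbitrarily, with a finite field. For $i,j\in\Gamma^4$ let $i\cdot j=\sum_ki_kj_k\in\Gamma$.

\begin{definition}
Alice receives $(x,i)\in V\times\Gamma^4$ and Bob receives $(y,j)\in V\times\Gamma^4$. With $(g,\tau)=i\cdot j$,
\[
\Sing\big((x,i),(y,j)\big)=
\begin{cases}
1&\text{if $\det(x-gy-\tau)=0$ in $K$;}\\
0&\text{otherwise.}
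\end{cases}
\]
\end{definition}

Composing with any surjection from bit strings onto $V\times\Gamma^4$ makes this a total function on $\{0,1\}^N\times\{0,1\}^N$, with $N\in\Theta(n)$.

\section{Intuition behind the new separation}

A determinant that is not identically zero is non-zero at most places of $\mathcal E$. So $\Sing$ has a built-in gap, and over a field of constant size a swap test detects it. The referee learns the key $(g,\tau)$ from the short strings $i$ and $j$, and applies it to a quantum message \emph{after} that message has been sent. Classical players have to choose their places before the key is known, and they need about $\sqrt n$ places each to produce a collision.

\subsection{Towards the lower bound}

We compare independent inputs with inputs for which $x-gy-\tau$ is a sum of five random matrices of rank one. The argument has three parts.
\begin{itemize}
\item The large Fourier coefficients of rank-one noise are those of a noise that acts \emph{independently} at the places of $K$. This suggests moving from $V$ to a product space $\Omega$.
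\item Copying the low-degree Fourier coefficients of a message function from $V$ to $\Omega$ produces ``probabilities'' that may be negative. We show that, once they are damped by the noise, little is lost by correcting them.
\item On $\Omega$ the chain rule is available, and it shows that $c$-bit messages have mutual information $O(c^2/n)$.
\end{itemize}

\section{Solving $\Sing$ with simultaneous quantum messages}

Let $z=x-gy-\tau$. Its determinant lies in $\LL(6D)$, so it either is zero or vanishes at no more than $7200n<|\mathcal E|/2$ places of $\mathcal E$. Let $\mathcal M$ be the set of singular matrices in $\F_q^{6\times6}$, and let $\vartheta$ be the fraction of $P\in\mathcal E$ with $z(P)\in\mathcal M$. On \emph{every} input, $\vartheta=1$ if the answer is $1$, and $\vartheta<1/2$ if the answer is $0$.

\paragraph{A protocol for $\Sing$.}
Alice sends $i$ and Bob sends $j$. They also send copies of, respectively,
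\[
\frac1{\sqrt{|\mathcal E|}}\sum_{P\in\mathcal E}\ket P\ket{x(P)}
\qquad\text{and}\qquad
\frac1{\sqrt{|\mathcal E||\mathcal M|}}\sum_{P\in\mathcal E}\sum_{M\in\mathcal M}\ket P\ket{y(P)+M}.
\]
The referee computes $(g,\tau)$ and applies the permutation $\ket P\ket M\mapsto\ket{gP}\ket{M+\tau(gP)}$ to Bob's states. Since $(gy)(gP)=y(P)$, this replaces $y$ by $gy+\tau$. The inner product of the two states is now $\vartheta/\sqrt{|\mathcal M|}$, so the swap test accepts with probability $\frac12+\frac{\vartheta^2}{2|\mathcal M|}$. As $|\mathcal M|$ is a constant, a constant number of copies suffices.

There is also a classical protocol. Using the shared randomness, each player independently selects every place of $\mathcal E$ with probability $2/\sqrt n$, and sends the selected values together with $i$ or $j$. The referee answers $0$ if he can compute a non-singular $z(P)$. On a $0$-input there are more than $n$ such places, each available independently with probability $4/n$. Aborting when a sample exceeds $100$ times its expected size keeps the error below $1/3$.

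\begin{corollary}\label{c:upper}
$\QII(\Sing)\in O(\log n)$ and $\RIIp(\Sing)\in O(\sqrt n)$.
\end{corollary}

\section{An analytic interlude}

\subsection{A product space and its noise}

For each place $P$ of degree at most $n$, let $k_P=\lfloor n/\deg P\rfloor$ and
\[
\Sigma_P=\big(\OO_P(D)/\OO_P(D-k_PP)\big)^{6\times6},\qquad\Omega=\prod\nolimits_P\Sigma_P .
\]
Then $|\Sigma_P|\le q^{36n}$. A non-zero element of $\LL(D)$ cannot vanish on all of $\mathcal E$, so we regard $V$ as a subgroup of $\Omega$. The action of $G$ extends to $\Omega$, with $g$ mapping $\Sigma_P$ onto $\Sigma_{gP}$.

Let $\pi$ denote a local parameter at $P$. The \emph{order} of a character $\chi_P$ of $\Sigma_P$ is the least $h\ge0$ such that $\chi_P$ is trivial on $\pi^h\Sigma_P$, and its \emph{degree} is $|\chi_P|=h\deg P$. A character $\chi=(\chi_P)$ of $\Omega$ has degree $|\chi|=\sum_P|\chi_P|$; note that $|\chi\chi'|\le|\chi|+|\chi'|$. The degree of a function $Q=\sum_\chi\hat Q(\chi)\chi$, and its parts $Q^{\le d}$ and $Q^{>d}$, are defined accordingly.

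Call a distribution $\mu$ on $\Omega$ \emph{$n$-uniform} if $\E_\mu\chi=0$ whenever $1\le|\chi|\le n$. Characters of degree at most $n/2$ are orthonormal under every such $\mu$. The uniform distribution on $\Omega$ is $n$-uniform, and by~\eqref{e:onto} so is the uniform distribution on $V$.

We use two kinds of noise, both symmetric and $G$-invariant.
\begin{itemize}
\item \emph{Algebraic noise} $\nu$ is the distribution of $uv^{\mathsf T}\in V$ for uniform $u\in\LL(D_1)^6$ and $v\in\LL(D_2)^6$.
\item \emph{Product noise} $e\in\Omega$ has independent coordinates $e_P=uv^{\mathsf T}$, where $u$ and $v$ are uniform in $(\OO_P(D_1)/\OO_P(D_1-k_PP))^6$ and $(\OO_P(D_2)/\OO_P(D_2-k_PP))^6$.
\end{itemize}
Let $w(\chi)=\E\chi(e)$ and $(WQ)(z)=\E Q(z+e)$, so that $W\chi=w(\chi)\chi$. Let $W_P$ be the corresponding operator on $\Sigma_P$.

Part (b) of the next lemma is a version of the classical description of low-rank Hankel forms (cf.~\cite{EKS88}).

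\begin{lemma}\label{l:spec}
\begin{itemize}
\item[(a)] $0<w(\chi)\le q^{-|\chi|}$.
\item[(b)] If $|\chi|\le n$, then $\E_\nu\chi=w(\chi)$. If a character $\varphi$ of $V$ is not the restriction of a character of degree at most $n/4$, then $0<\E_\nu\varphi\le q^{-n/144}$.
\item[(c)] For some constant $C_0$ and every $d$, at most $2^{n/8+C_0d}$ characters have degree at most $d$.
\end{itemize}
\end{lemma}

\begin{proof}
Every character of $V$ or of $\Sigma_P$ is a fixed non-trivial additive character of $\F_q$ composed with a linear functional $\Phi$. Its mean at $uv^{\mathsf T}$ is $q^{-\rho}$, where $\rho$ is the rank of the bilinear form $\Phi(uv^{\mathsf T})$. For each matrix position $(a,b)$, this rank is at least that of the form $\Phi_{ab}(u_av_b)$.

(a) If $\chi_P$ has order $h\ge1$, then some $\Phi_{ab}$ vanishes on the multiples of $\pi^h$ but not on those of $\pi^{h-1}$. The left kernel of its form consists exactly of the multiples of $\pi^h$, so $\rho\ge h\deg P$. Now multiply over the places.

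(b) The first statement follows from~\eqref{e:onto}, applied to $u$ and $v$. For the second, suppose that $\rho\le n/144$. Fix $(a,b)$ and let $U\subseteq\LL(D_1)$ be the left kernel of the form of $\Phi_{ab}$. It has codimension at most $\rho$, so $U\neq0$.

Call an effective divisor $E$ \emph{admissible} if $\deg E\le400n$ and $\Phi_{ab}$ vanishes on $\LL(D-E)$. For $0\ne u\in U$ the divisor $E=(u)+D_1$ is admissible, because $u\LL(D_2)=\LL(D-E)$. If $E_1$ and $E_2$ are admissible, then $\deg(D-\max(E_1,E_2))\ge400n$, and counting dimensions by Riemann--Roch gives
\[
\LL(D-E_1)+\LL(D-E_2)=\LL(D-\min(E_1,E_2)).
\]
So there is a least admissible divisor $E_{ab}$, and $U\subseteq\LL(D_1-E_{ab})$. The codimension of the latter space in $\LL(D_1)$ is at least $\min(\deg E_{ab},n)$, again by Riemann--Roch. (If $\deg E_{ab}>n$, first add a multiple of a rational place to $D_1-E_{ab}$ to reach degree $399n$.) Hence $\deg E_{ab}\le n/144$.

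Thus $\Phi$ vanishes on $\LL(D-E)^{6\times6}$ for $E=\sum_{a,b}E_{ab}$, which has degree at most $n/4$. By~\eqref{e:onto}, $\varphi$ is the restriction of a character of degree at most $n/4$.

(c) The group $\Sigma_P$ has at most $q^{36h\deg P}$ characters of order $h$. At most $n$ places lie above each place of $K_0$, and none has smaller degree than the place below it. So, for small $t>0$,
\[
\sum\nolimits_\chi t^{|\chi|}\le\prod\nolimits_P\big(1-(q^{36}t)^{\deg P}\big)^{-1}\le\zeta(q^{36}t)^n,
\]
where $\zeta$ is the zeta function of $K_0$, a convergent power series with $\zeta(0)=1$. Choose a constant $t\in(0,1)$ with $\zeta(q^{36}t)\le2^{1/8}$ and let $C_0=\log_2(1/t)$.
\end{proof}

\begin{lemma}\label{l:local}
For every $p\ge0$ on $\Sigma_P$,
\[
\Ent(W_Pp)\le\tfrac{23}{24}\Ent(p)\qquad\text{and}\qquad\Hel(W_Pp)\le\frac{C\Ent(p)}{\deg P}.
\]
\end{lemma}

\begin{proof}
Let $p_v$ be the average of $p$ along the subgroup $\Lambda_v=\{uv^{\mathsf T}\}_u$, so that $W_Pp=\E_vp_v$. With probability at least $1/4$, six independent vectors $v_1,\dots,v_6$ are linearly independent modulo $\pi$. In that case $\Sigma_P=\bigoplus_k\Lambda_{v_k}$, and Fact~\ref{f:han} gives $\sum_k\Ent(p_{v_k})\le5\Ent(p)$. In any case the sum is at most $6\Ent(p)$. Convexity of $\Ent$ gives the first inequality.

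For the second, we may assume $\E p=1$. Then $\Ent(p)=\E\kappa(p)$, where $\kappa(x)=x\ln x-x+1$. Let $\Delta=2^{1+\deg P}$. We have $\kappa(x)\ge(x-1)^2/(2\Delta)$ for $x\le\Delta$, and $\kappa(x)\ge x\deg P/3$ for $x>\Delta$. So $p_0=p\cdot\one[p\le\Delta]$ and $p_1=p-p_0$ satisfy
\[
\E p_1\le3\Ent(p)/\deg P,\qquad \|p_0-\E p_0\|_2^2\le\|p_0-1\|_2^2\le3\Delta\Ent(p).
\]
If $x\ge0$ and $x-1=a+b$, then $(\sqrt x-1)^2\le\min\{(a+b)^2,|a+b|\}\le4a^2+2|b|$. Take $a=W_Pp_0-\E p_0$ and $b=W_Pp_1-\E p_1$. By Lemma~\ref{l:spec}(a),
\[
\Hel(W_Pp)\le12\Delta q^{-2\deg P}\Ent(p)+4\E p_1\le C\Ent(p)/\deg P.\qedhere
\]
\end{proof}

\subsection{Transferring bounded functions}

\begin{lemma}\label{l:norms}
For $|\theta|\le1$ there are positive weights $\omega_\theta(\chi)=\omega_\theta(\bar\chi)$, with $\omega_\theta(1)=1$, that have the following properties for $0<\theta\le1$. Write $\|Q\|_{(\theta)}^2=\sum_\chi|\hat Q(\chi)|^2\omega_\theta(\chi)$.
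\begin{itemize}
\item[(a)] If $\mu$ is $n$-uniform and $Q,Q'$ have degree at most $n/2$, then $\E_\mu|W(QQ')|\le\|Q\|_{(\theta)}\|Q'\|_{(-\theta)}$.
\item[(b)] $\omega_\theta(\chi)\ge e^{\theta|\chi|/2}$, and $\omega_{\theta'}(\chi)\,\omega_{-\theta}(\chi)\le1$ for $\theta'=\theta/(1+\theta)$.
\end{itemize}
\end{lemma}

\begin{proof}
Fix $P$, and let $\mathcal F_k$ be the $\sigma$-algebra generated by the local vectors $u,v$ modulo $\pi^k$, for $0\le k\le k_P$. Write $\chi_P(uv^{\mathsf T})=\sum_k\Delta_k$, where $\Delta_0$ is the mean and $\Delta_k$ is the $k$-th martingale difference. Define
\[
m_\theta(\chi_P)=\sum\nolimits_ke^{\theta k\deg P/2}\Delta_k,\qquad
m_\theta(\chi)=\prod\nolimits_Pm_\theta(\chi_P),\qquad
\omega_\theta(\chi)=\E|m_\theta(\chi)|^2 .
\]

(a) Martingale differences with distinct indices are orthogonal, even when they come from different characters, and distinct places are independent. Hence $\E[m_\theta(\chi)m_{-\theta}(\chi')]=w(\chi\chi')$, and
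\[
W(QQ')(z)=\E\Big[\sum\nolimits_\chi\hat Q(\chi)\chi(z)m_\theta(\chi)\cdot\sum\nolimits_{\chi'}\hat Q'(\chi')\chi'(z)m_{-\theta}(\chi')\Big].
\]
Apply Cauchy--Schwarz jointly over the noise and $z\sim\mu$, and use the orthonormality of the characters under $\mu$.

(b) The weights are multiplicative over the places, so it is enough to consider one non-trivial $\chi_P$, of order $h$ and degree $a=h\deg P\ge1$. Let $\sigma_k=\E|\E[\chi_P(uv^{\mathsf T})\mid\mathcal F_k]|^2$, so $\sigma_h=1$. Conditioning also on the whole of $v$ can only increase this quantity. It then becomes the probability over $v$ that $\chi_P(\pi^ku'v^{\mathsf T})=1$ for all $u'$, which is the value of $w$ at the character $\chi_P(\pi^k\,\cdot)$. For $k\le h$ that character has order $h-k$, so $\sigma_k\le q^{-(h-k)\deg P}$ by Lemma~\ref{l:spec}(a).

Let $J$ take the value $(h-k)\deg P$ with probability $\sigma_k-\sigma_{k-1}$, for $0\le k\le h$ and $\sigma_{-1}=0$. Then $\omega_\theta(\chi_P)=\E e^{\theta(a-J)}$ for both signs of $\theta$, and $\Pr[J=x]\le q^{-x}$ for every integer $x\geq0$. As $q>100$, we get $\E J\le1/2$ and $\E[J^2e^J]\le1/20$. Jensen's inequality gives $\omega_\theta(\chi_P)\ge e^{\theta a/2}$. Finally, $e^{sJ}\le1+sJ+s^2J^2e^J$ for $|s|\le1$, and $\theta-\theta'\ge\theta^2/2$. Therefore
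\[
\ln\big(\omega_{\theta'}(\chi_P)\,\omega_{-\theta}(\chi_P)\big)\le-(\theta-\theta')(a-\E J)+\frac{\theta^2}{10}\le-\frac{\theta^2}4+\frac{\theta^2}{10}<0.\qedhere
\]
\end{proof}

For an $n$-uniform $\mu$ and a real function $f$ on its support, define the real function
\[
S_\mu f=\sum_{|\chi|\le n/4}w(\chi)\,\E_\mu[f\bar\chi]\,\chi
\]
on $\Omega$. Then $S_\mu1=1$, and
\begin{equation}\label{e:dual}
\E[Q\cdot S_\mu f]=\E_\mu[f\cdot WQ]\quad\text{whenever }\deg Q\le n/4 .
\end{equation}
Bessel's inequality and Lemma~\ref{l:spec}(a) give $\|S_\mu f\|_2\le1$ and $\|(S_\mu f)^{>d}\|_2\le2^{-d}$ when $|f|\le1$.

\begin{lemma}[Transfer]\label{l:transfer}
For every $\varepsilon>0$ there is $\eta>0$ such that the following holds for large $n$. If $\mu$ and $\mu'$ are $n$-uniform and $|f|\le1$, then $S_\mu f=F_1+F_2$, where $|F_1|\le1+\varepsilon$ everywhere and $\|F_2\|_{L^2(\mu')}\le2^{-\eta\sqrt n}$.
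\end{lemma}

\begin{proof}
Let $F=S_\mu f$ and $d=\lfloor n/(32+8C_0)\rfloor$. We approximate the powers of $F$ by functions of degree $d$.

Let $Q$ be real of degree at most $d$, and let $R=(FQ)^{\le n/4-d}$. For $0<\theta\le1$ and $\theta'=\theta/(1+\theta)$, put $Q'=\sum_\chi\omega_{\theta'}(\chi)\hat R(\chi)\chi$. By~\eqref{e:dual} and Lemma~\ref{l:norms},
\[
\|R\|_{(\theta')}^2=\E[FQQ']=\E_\mu[f\cdot W(QQ')]\le\|Q\|_{(\theta)}\|Q'\|_{(-\theta)}\le\|Q\|_{(\theta)}\|R\|_{(\theta')}.
\]
So
\begin{equation}\label{e:step}
\big\|(FQ)^{\le n/4-d}\big\|_{(\theta')}\le\|Q\|_{(\theta)} .
\end{equation}
Only $F^{>n/4-2d}$ contributes to the remaining part of $FQ$. By Lemma~\ref{l:spec}(c), $\|Q\|_\infty\le2^{n/16+C_0d/2}\|Q\|_2$. Hence
\begin{equation}\label{e:top}
\big\|(FQ)^{>n/4-d}\big\|_2\le2^{-(n/4-2d)}\|Q\|_\infty\le2^{-n/8}\|Q\|_2 .
\end{equation}

Now let $s=\lceil\sqrt n\rceil$ and $Q_0=1$. For $1\le l\le s$ put
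\[
Q_l=(FQ_{l-1})^{\le d},\qquad r_l=FQ_{l-1}-Q_l .
\]
Passing from $\theta$ to $\theta'$ increases $1/\theta$ by one. So induction with~\eqref{e:step} gives
\[
\|Q_l\|_2\le\|Q_l\|_{(1/(l+1))}\le\big\|(FQ_{l-1})^{\le n/4-d}\big\|_{(1/(l+1))}\le1 .
\]
Together with Lemma~\ref{l:norms}(b) and~\eqref{e:top}, this yields
\[
\|r_l\|_2\le e^{-d/(4(l+1))}+2^{-n/8}\le2^{-\Omega(\sqrt n)} .
\]
All $Q_l$ and $r_l$ have degree at most $n/2$, so the same $L^2$-bounds hold under $\mu'$.

The definitions give the pointwise identity $F^s=Q_s+\sum_{l=1}^sF^{s-l}r_l$. Where $|F|>1+\varepsilon$, dividing by $|F|^{s-1}$ gives
\[
|F|\le(1+\varepsilon)^{1-s}|Q_s|+\sum\nolimits_l|r_l| .
\]
The right-hand side has $L^2(\mu')$-norm $2^{-\Omega(\sqrt n)}$. Take $F_2=F\cdot\one[|F|>1+\varepsilon]$.
\end{proof}

\section{The $\RIIp$-complexity of $\Sing$ -- a lower bound}

We first bound the correlation of short messages on $\Omega$, and then reduce protocols for $\Sing$ to that setting.

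\subsection{Messages on the product space}

\begin{definition}[product experiment]
Let $\alpha_i$ and $\beta_j$, for $i,j\in\Gamma^4$, be randomised maps from $\Omega$ to $\{0,1\}^c$, where $c\ge1$. Choose $i,j$ and $Y\in\Omega$ uniformly, and let $e,e',e''$ be independent samples of product noise. With $(g,\tau)=i\cdot j$, put
\[
X=gY+\tau+e,\qquad A=\alpha_i(X+e'),\qquad B=\beta_j(Y+e'').
\]
\end{definition}

\begin{lemma}\label{l:product}
In the product experiment, $I(A:B\mid i,j)\le Cc^2/n$.
\end{lemma}

\begin{proof}
\emph{Step 1: the information about single places.}
Fix $i$, and let $\tilde X=X+e'$. Write $X_{-P}$ for all coordinates other than $P$, and define
\[
p_a(u)=\Pr[A=a\mid X_{-P},\tilde X_P=u],\qquad\lambda_P=\E_{X_{-P}}\sum\nolimits_a\Ent(p_a).
\]
Then $\Pr[A=a\mid X]=(W_Pp_a)(X_P)$. By Lemma~\ref{l:local},
\[
I(A:\tilde X_P\mid X)=\E\sum\nolimits_a\big(\Ent(p_a)-\Ent(W_Pp_a)\big)\ge\lambda_P/24 .
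\]
Given $X$, the coordinates of $\tilde X$ are independent. So $\sum_P\lambda_P\le24\,I(A:\tilde X\mid X)\le24c$.

Let $U$ be a set of places not containing $P$, and let $f$ be the density of $X_P$ given $(A,X_U)$, relative to the uniform distribution. We claim that
\begin{equation}\label{e:infl}
\E\Ent(f)\le\lambda_P,\qquad\E\Hel(f)\le C\lambda_P/\deg P .
\end{equation}
The left-hand sides are the relative entropy and the squared Hellinger distance between the joint law of $(A,X_U)$ and $X_P$ and the product of their marginals. By data processing, both are largest when $U$ contains all other places. In that case they equal $\E\sum_a\Ent(W_Pp_a)$ and $\E\sum_a\Hel(W_Pp_a)$, and Lemma~\ref{l:local} applies.

Define $\lambda'_P$ from $\beta_j$ in the same way. The numbers $\lambda_P$ depend only on $i$, and the $\lambda'_P$ only on $j$.

\smallskip\emph{Step 2: the chain rule.}
Fix $i,j,g$ and a shift $t\in\Omega$, and suppose that $X=Y'+t$, where $Y'=gY$ is uniform. Fix an ordering of the places, independent of all these choices. For a place $P$, let $f$ be the density of $X_P$ given $(A,X_{<P})$. Let $f'$ be the density of $Y'_P$ given $(B,Y'_{<P})$. Neither definition involves $t$, and $f'$ satisfies~\eqref{e:infl} with $\lambda'_{g^{-1}P}$ in place of $\lambda_P$. Put
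\[
f_0=f\cdot\one[f\le2],\qquad f_1=f-f_0,\qquad m=\E f_1,\qquad\tilde f=f_0-\E f_0,
\]
and use the same notation, with primes, for $f'$.

Let $f''$ be the density of $X_P$ given $(A,B,X_{<P})$. The messages are independent given $X$, so
\[
I(A:B)=I(A:X)+I(B:X)-I(AB:X)=\sum\nolimits_P\E\ln\frac{f(X_P)f'(Y'_P)}{f''(X_P)} .
\]
The function
\[
h(u)=f_0(u)f_0'(u-t_P)+f_1(u)+f_1'(u-t_P)
\]
is determined by $(A,B,X_{<P})$, is non-negative, and is almost surely positive at $X_P$. Relative entropy is non-negative, so $\E\ln f''(X_P)\ge\E\ln\big(h(X_P)/\E_uh(u)\big)$. Moreover,
\begin{align*}
\ln\E_uh(u)&\le\E_uh(u)-1=mm'+\E_u\big[\tilde f(X_P+u)\tilde f'(Y'_P+u)\big],\\
\ln\frac{f(X_P)f'(Y'_P)}{h(X_P)}&\le\one[f(X_P)>2]\ln f'(Y'_P)+\one[f'(Y'_P)>2]\ln f(X_P).
\end{align*}
The second line is checked separately for the four values of the two indicators. Therefore
\begin{equation}\label{e:chain}
I(A:B)\le\sum\nolimits_P\E\ip{\phi_P}{\psi_P},
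\end{equation}
where $\phi_P,\psi_P\in\mathbb R^3\oplus L^2(\Sigma_P)$ are given by
\begin{align*}
\phi_P&=\big(\one[f(X_P)>2],\ \ln f(X_P),\ m,\ \tilde f(X_P+\cdot)\big),\\
\psi_P&=\big(\ln f'(Y'_P),\ \one[f'(Y'_P)>2],\ m',\ \tilde f'(Y'_P+\cdot)\big).
\end{align*}
Here $\phi_P$ is a function of $(X,A)$ and $\psi_P$ is a function of $(Y',B)$, and neither involves $t$.

We estimate these vectors. Pointwise comparison with $(\sqrt f-1)^2$ gives
\[
m\le12\Hel(f),\qquad\|\tilde f\|_2^2\le\|f_0-1\|_2^2\le6\Hel(f);
\]
also $m\le1$ and $\|\tilde f\|_2\le1$. Given $(A,X_{<P})$, the first three components of $\phi_P$ have means $m$, $\Ent(f)$ and $m$. The last one has mean
\[
u\mapsto\E_v\big[(f_0(v)-1+f_1(v))\,\tilde f(v+u)\big],
\]
whose $L^2$-norm is at most $(\|f_0-1\|_2+m)\|\tilde f\|_2\le18\Hel(f)$. The same holds for $\psi_P$. So~\eqref{e:infl} gives
\begin{equation}\label{e:means}
\ip{\E\phi_P}{\E\psi_P}\le\frac{C\lambda_P\lambda'_{g^{-1}P}}{\deg P}.
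\end{equation}
Since $x\ln^2x\le Cn^2(\sqrt x-1)^2$ for $0\le x\le q^{36n}$, we also have $\E\|\phi_P\|^2\le Cn^2\lambda_P$, and similarly for $\psi_P$. Define
\[
\Phi_i(x)=\E[(\phi_P)_P\mid X=x],\qquad\Psi_{j,g}(y)=\E[(\psi_P)_P\mid Y'=y].
\]
These vector-valued functions on $\Omega$ have squared $L^2$-norm at most $Cn^2c$. The right-hand side of~\eqref{e:chain} equals $\E_X\ip{\Phi_i(X)}{\Psi_{j,g}(X-t)}$.

\smallskip\emph{Step 3: averaging over the key.}
Given $i$ and $j$, the noise $e$ is independent of $A$, so conditioning on $e$ cannot decrease the mutual information. Step 2 with $t=\tau+e$ gives
\[
I(A:B\mid i,j)\le\E_{i,j}\,b_{i\cdot j}(i,j),\qquad
b_{(g,\tau)}(i,j)=\E_{X,e}\ip{\Phi_i(X)}{\Psi_{j,g}(X-\tau-e)}.
\]
We replace $i\cdot j$ by an independent key, using the inner-product argument of~\cite{CG88}. For $\gamma\in\Gamma$,
\[
\one[i\cdot j=\gamma]-\frac1{|\Gamma|}=\frac1{|\Gamma|}\sum_{\varphi\ne1}\varphi(i\cdot j-\gamma),
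\]
where $\varphi$ ranges over the additive characters of the field $\Gamma$. Each $(\varphi(i\cdot j-\gamma))_{i,j}$ is a Hadamard matrix of order $|\Gamma|^4$. For fixed $\gamma$, the number $b_\gamma(i,j)$ is the inner product of a vector depending on $i$ with one depending on $j$, both of squared norm at most $Cn^2c$. Summing over $\gamma$,
\[
\big|\E_{i,j}b_{i\cdot j}(i,j)-\E_{i,j,\gamma}b_\gamma(i,j)\big|\le|\Gamma|\cdot|\Gamma|^{-2}\cdot Cn^2c\le Cc/n .
\]

Next, $|\E_{\tau,e}\chi(\tau+e)|\le n^{-3}$ for every character $\chi\ne1$ of $\Omega$. If $\chi$ is non-trivial on $V$, this follows from~\eqref{e:bias}. Otherwise $|\chi|>n$, and it follows from Lemma~\ref{l:spec}(a). By Parseval's identity and Cauchy--Schwarz,
\[
\E_\tau b_{(g,\tau)}(i,j)\le\ip{\E\Phi_i}{\E\Psi_{j,g}}+Cc/n .
\]
Finally, \eqref{e:means} and~\eqref{e:orbit} give
\[
\E_g\ip{\E\Phi_i}{\E\Psi_{j,g}}\le C\sum_{P,P'}\frac{\lambda_P\lambda'_{P'}}{\deg P}\cdot\frac{\deg P}n\le\frac{Cc^2}n.\qedhere
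\]
\end{proof}

\subsection{From protocols for $\Sing$ to the product experiment}

Let $\varepsilon=1/100$, take $\eta$ from Lemma~\ref{l:transfer}, and put $\delta=2^{-\eta\sqrt n}$.

\begin{lemma}\label{l:reduce}
Let $n$ be large and $1\le c\le\eta\sqrt n/2$. If $\Sing$ has an $\RIIp$-protocol with $c$-bit messages, then some product experiment with $c$-bit messages has $I(A:B\mid i,j)\ge2/25$.
\end{lemma}

\begin{proof}
Consider two input distributions. In both, $i$, $j$ and $y$ are uniform and independent.
\begin{itemize}
\item Under $\mu_1$, we let $x=gy+\tau+e_1+\dots+e_5$ with independent $e_k\sim\nu$. Then $x-gy-\tau$ has rank at most $5$, so the answer is $1$.
\item Under $\mu_0$, the matrix $x$ is uniform and independent. By~\eqref{e:onto}, the values of $x-gy-\tau$ at any $n$ places of $\mathcal E$ are independent and uniform. So the answer is $0$ with probability $1-2^{-\Omega(n)}$.
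\end{itemize}
Fixing the randomness gives a deterministic protocol whose acceptance probability under $\mu_1$ exceeds that under $\mu_0$ by at least $1/3-o(1)$.

Fix $i$ and $j$, and hence $(g,\tau)$. Let $\one_a$ and $\one'_b$ be the indicators, on $V$, of Alice sending $a$ and of Bob sending $b$. Let $\mathcal A$ be the set of accepted pairs $(a,b)$, and let $\mu$ be uniform on $V$. Put
\[
p_a=S_\mu\one_a,\qquad p'_b=S_\mu\one'_b .
\]
For functions $p,p'$ on $\Omega$, write
\[
[p,p']=\E\big[p(gY+\tau+e+e'+e'')\,p'(Y)\big],
\]
where $Y\in\Omega$ is uniform and $e,e',e''$ are independent samples of product noise. Both arguments are evaluated at uniformly distributed points.

\smallskip\emph{The functions $p_a,p'_b$ reproduce the message probabilities.}
Under $\mu_0$ the pair $(a,b)$ has probability $\E p_a\cdot\E p'_b$. Under $\mu_1$ its probability is
\[
\sum\nolimits_\varphi\E_\mu[\one_a\bar\varphi]\;(\E_\nu\varphi)^5\;\varphi(\tau)\;\E_{y\sim\mu}[\one'_b(y)\varphi(gy)],
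\]
where $\varphi$ ranges over the characters of $V$. Characters of $\Omega$ of degree at most $n/4$ have distinct restrictions to $V$. By Lemma~\ref{l:spec}(b) and~\eqref{e:dual}, the terms of these restrictions add up to exactly $[p_a,p'_b]$: one factor $w(\chi)$ comes from $p_a$, one from $p'_b$ and three from the noise. By Lemma~\ref{l:spec}(b) and Cauchy--Schwarz, the other terms contribute at most $q^{-5n/144}$ in absolute value. Summed over all $4^c$ pairs, this error is $o(1)$.

\smallskip\emph{They are close to genuine probabilities.}
We have $\sum_ap_a=1$. Let $h_a$ be the sign of $p_a$, and let $\mathcal U$ be the uniform distribution on $\Omega$. By the definition of the operators and by Lemma~\ref{l:transfer}, applied from $\mathcal U$ to $\mu$,
\[
\E|p_a|=\E[h_a\,S_\mu\one_a]=\E_\mu[\one_a\,S_{\mathcal U}h_a]\le(1+\varepsilon)\E_\mu\one_a+\delta .
\]
Define $\tilde p_a=\max(p_a,0)/\sum_{a'}\max(p_{a'},0)$. At every point of $\Omega$ this is a probability distribution over $a$, and $\sum_a|p_a-\tilde p_a|=\sum_a|p_a|-1$. As $2^c\delta\in o(1)$,
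\begin{equation}\label{e:close}
\E\sum\nolimits_a|p_a-\tilde p_a|\le\varepsilon+2^c\delta\le2\varepsilon .
\end{equation}
Define $\tilde p'_b$ in the same way; it satisfies the same bound. The functions $\tilde p_a$ depend only on $i$, and the $\tilde p'_b$ only on $j$. So they define randomised maps $\alpha_i$ and $\beta_j$. Product noise is symmetric and $G$-invariant, so in the resulting experiment $\Pr[A=a,B=b\mid i,j]=[\tilde p_a,\tilde p'_b]$. The marginals are $\E\tilde p_a$ and $\E\tilde p'_b$.

\smallskip\emph{The correction preserves the advantage.}
Let $F_a=\sum_{b:(a,b)\in\mathcal A}p'_b$. Then
\[
\sum_{(a,b)\in\mathcal A}\big([p_a,p'_b]-[\tilde p_a,\tilde p'_b]\big)
=\sum_a[p_a-\tilde p_a,F_a]+\sum_{(a,b)\in\mathcal A}[\tilde p_a,p'_b-\tilde p'_b].
\]
The last sum is at most $2\varepsilon$ in absolute value, by~\eqref{e:close} for Bob. Each $F_a$ is the image under $S_\mu$ of a $\{0,1\}$-valued function. By Lemma~\ref{l:transfer}, now applied from $\mu$ to $\mathcal U$, it is a function bounded by $1+\varepsilon$ plus a function of $L^2$-norm at most $\delta$. Since $\|p_a-\tilde p_a\|_2\le2$, the first sum on the right is at most $2\varepsilon(1+\varepsilon)+2^{c+1}\delta$ in absolute value. Likewise, \eqref{e:close} shows that the products of the marginals change by at most $4\varepsilon$ in total.

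Consider the total variation distance between the law of $(A,B)$ given $i,j$ and the product of its marginals. Averaged over $i$ and $j$, it is at least $1/3-9\varepsilon-o(1)>1/5$. Pinsker's inequality and convexity complete the proof.
\end{proof}

A protocol of cost less than $c$ can be assumed to have $c$-bit messages. By Lemmas~\ref{l:product} and~\ref{l:reduce}, either $c>\eta\sqrt n/2$ or $Cc^2/n\ge2/25$.

\begin{corollary}\label{c:lower}
$\RIIp(\Sing)\in\Omega(\sqrt n)$.
\end{corollary}

\section{Conclusion}

Corollaries~\ref{c:upper} and~\ref{c:lower}, with padding for the intermediate input lengths, give the main result.

\begin{theorem}
There is a family of total functions $\Sing:\{0,1\}^N\times\{0,1\}^N\to\{0,1\}$ such that
\[
\QII(\Sing)\in O(\log N)\qquad\text{and}\qquad\RIIp(\Sing)\in\Theta(\sqrt N).
\]
\end{theorem}

The quantum bound is tight too. Shi and Zhu~\cite{SZ08} showed that a quantum SMP protocol of cost $k$ can be simulated in $\RIIp$ at cost $2^{O(k)}$, so $\QII(\Sing)\in\Omega(\log N)$.

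\paragraph{The landscape for total functions, and further questions.}
An exponential quantum advantage for a total function is now known in three settings:
\begin{itemize}
\item simultaneous messages with private randomness~\cite{BCWW01,NS96};
\item interactive communication~\cite{G26a,LG26};
\item simultaneous messages with shared randomness, by this work, even when only the classical players are given that resource.
\end{itemize}
Our function says nothing about the one-way layout, where it costs $O(\log N)$ classical bits: Alice sends $i$ and her values at a few random places. The following question, also raised in~\cite{G17,ADGG26}, remains.

\begin{question}
Can a total function exponentially separate quantum from classical one-way communication?
\end{question}

For relations, $\QII$ can outperform even classical interaction~\cite{G20}.

\begin{question}
Can it do so for a function, partial or total?
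\end{question}

Our classical bound is limited by the birthday protocol.

\begin{question}
Is there a total function with poly-logarithmic complexity in $\QII$ and complexity $N^{1/2+\Omega(1)}$ in $\RIIp$?
\end{question}

\end{document}
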